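# Distributed averaging over arbitrarily time-varying graphs in subquadratic time via random representatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies how fast $n$ agents can compute an average using short messages when their undirected communication graph changes arbitrarily, subject only to uniform joint connectivity. Linear time is attainable on fixed graphs, whereas the best known bounds on time-varying graphs have stayed quadratic in $n$, up to logarithmic factors. We show that quadratic time is not necessary if the graph sequence does not depend on the agents' coin flips. In the proposed algorithm, randomly chosen representatives absorb the values around them through a deliberately unbalanced iteration and then broadcast what they have collected. It reaches accuracy $\varepsilon$ in $O(n^{4/3}\log(n/\varepsilon))$ steps when neighbors may exchange three messages per step, and in $O(n^{5/3}\log(n/\varepsilon))$ steps when each agent makes a single blind broadcast per step. With $O(\log n)$-bit messages it computes sums and the network size exactly. An example shows that linear schemes with graph-independent coefficients need order $n^2$ steps, however much memory they use.

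## 1 Introduction

Averaging is the basic subroutine of distributed optimization [2] and of equilibrium seeking over networks [3,4], and its speed largely determines how those methods scale. In mobile and wireless systems the links change while the computation runs. One therefore wants running times that hold for every sufficiently connected sequence of graphs.

For such sequences, Nedić, Olshevsky, Ozdaglar and Tsitsiklis [5] obtained a convergence time of $O(n^2\log(1/\varepsilon))$ in 2009. Quadratic time is necessary for smooth update rules with one state variable per agent [6]. On a fixed graph, Olshevsky [7] reduced the time to $O(n\log(1/\varepsilon))$ by adding momentum, but that argument needs a single mixing matrix. The optimal methods for time-varying networks in [8] scale linearly with the condition number of the mixing matrices, which is of order $n^2$ on a path.

The same barrier is known in distributed computing. Kuhn, Lynch and Oshman [9] computed sums and the network size in $O(n^2)$ rounds with $O(\log n)$-bit messages, and left open whether this can be improved. Network coding saves a logarithmic factor [10]. Against a strongly adaptive adversary, forwarding all inputs cannot save more than that [11]. Sampling gives relative error $\varepsilon$ in roughly $n/\varepsilon^2$ rounds [9,12], which is no gain for $\varepsilon\le n^{-1/2}$. The running times in [13,14] are governed by the diameter, which here can be of order $n$, and the linear-time algorithm in [15] uses long messages. To our knowledge, no bound $O(n^{2-c})$ with $c>0$ was available for exact or high-accuracy averaging with short messages, even for randomized algorithms on a graph sequence fixed in advance.

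We obtain such a bound by adapting the architecture that Meng and Li [1] developed for multi-cluster games. There, agents communicate within clusters, and one representative per cluster communicates with the other representatives. The overall matrix is unbalanced, but its left eigenvector is explicit. The imbalance can thus be undone by a scaling that depends on cluster size, and the state splits into a weighted mean and a contracting remainder. In [1] the hierarchy is part of the problem data and the graphs are fixed. Here we impose a hierarchy on a network that has none, in order to gain speed. The representatives are random, so they are well spread in most of the graphs, although no cluster need persist over time.

The contributions are the following.

1. We give an averaging algorithm with a constant number of registers per agent and running time $O(n^{4/3}\log(n/\varepsilon))$, for a fixed connectivity period. There is no restriction on the degrees or on how fast the graph changes.
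2. In the one-broadcast-per-round model of [9], we compute sums and the network size exactly in $O(n^{5/3}\log n)$ rounds with high probability. This answers the question of [9] for an oblivious adversary.
3. We show that momentum methods such as that of [7] cannot break the quadratic barrier on time-varying graphs.

Several ingredients come from elsewhere. The ratio of two conserved registers is the push-sum device [16]. Balancing local aggregation against global broadcast is classical on static networks [17]. Random walks towards random centers were used in [18] to reduce the number of messages in dynamic networks. The splitting of a tree into pieces of comparable size is in the style of [19], and the decay estimate is of the kind familiar from diffusion among random traps [20].

Section 2 states the problem, and Section 3 presents the algorithm and its guarantees. Section 4 gives the example, and Section 5 concludes. Proofs are collected in the Appendix.

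**Notations.** We write $[n]=\{1,\dots,n\}$. The vector of ones is $\mathbf 1$, and $e_i$ is the $i$th unit vector. The symbol $\|\cdot\|$ denotes the Euclidean norm and the induced matrix norm. For symmetric matrices, $P\preceq Q$ means that $Q-P$ is positive semi-definite. Graphs are undirected and have no self-loops. Constants hidden in $O(\cdot)$ are absolute unless stated otherwise.

## 2 Problem formulation

There are $n\ge16$ agents, and agent $i$ holds an input $x_i\in\mathbb R$. Let $\bar x=\mathbf 1^\top x/n$. At step $t=0,1,\dots$ the agents communicate over a graph $\mathcal G_t=([n],\mathcal E_t)$, in which agent $i$ has $d_i^t$ neighbors. Given $\varepsilon\in(0,1)$, they must produce outputs $\hat x_i$ satisfying

$$\|\hat x-\bar x\mathbf 1\|\le\varepsilon\,\|x-\bar x\mathbf 1\|. \tag{1}$$

Each message contains a constant number of numbers. Theorem 2 below also bounds their length in bits. Two communication protocols are considered.

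- **(H) Handshake.** In each step, neighbors may exchange a constant number of messages; we use three. A short exchange of this kind is also needed for Metropolis weights and for the load-balancing rule of [5].
- **(O) One-shot broadcast.** In each step, every agent composes one message before learning anything about $\mathcal G_t$, and its neighbors receive that message. This is the model of [9].

**Assumption 1.** There is a known integer $B\ge1$ such that, for every $k\ge0$, the union $\mathcal H_k$ of the graphs $\mathcal G_t$ with $kB\le t<(k+1)B$ is connected. These $B$ steps form the $k$th *window*.

**Assumption 2.** The sequence $(\mathcal G_t)$ does not depend on the agents' random bits.

**Assumption 3.** The agents have distinct identifiers in $[U]$, for a known $U$, and they know an integer $N$ with $n\le N\le4n$.

**Remark 1.** Assumption 1 is standard, and $B=1$ is the case treated in [9]. Assumption 2 holds whenever the graph sequence is given in advance, as in [3,4,5]. The sequence may still be chosen with full knowledge of the algorithm and the inputs. A constant-factor bound on $n$ is also used in [7], and Proposition 1 removes the need for it.

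## 3 Main result

The algorithm uses parameters $\eta\in(0,1/2]$ and $\delta\in(0,1)$, which control accuracy and failure probability. Set

$$s=\lceil N^{2/3}\rceil,\quad \kappa=384Bs^2\quad\text{under (H)},\qquad\quad s=\lceil N^{1/3}\rceil,\quad \kappa=18Ns^2\quad\text{under (O)},$$

$$\lambda=\ln(8BN/\delta),\qquad p=\min\{1,\lambda/s\},\qquad J=\lceil 8B^2\kappa\ln(1/\eta)\rceil. \tag{2}$$

Since $n\ge16$ and $N\le4n$, we have $2\le s\le n$.

Let $R$ be the set of representatives. The set $S_t$ of agents *served* at step $t$ is defined as follows. Under (H), it consists of $R$ and the neighbors of $R$ in $\mathcal G_t$. Under (O), it is $R$.

Put $\hat d_i^t=d_i^t$ for $i\notin S_t$, and $\hat d_i^t=0$ for $i\in S_t$. An edge $\{i,j\}\in\mathcal E_t$ with at least one unserved endpoint has weight

$$w_{ij}^t=\frac1{2\max\{\hat d_i^t,\hat d_j^t\}}\quad\text{under (H)},\qquad w_{ij}^t=\frac1{2N}\quad\text{under (O)}. \tag{3}$$

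All other pairs have weight zero.

---

**Algorithm 1: Random representative averaging**

**Initialization.** Each agent joins $R$ independently with probability $p$, and sets $y_i=x_i$ and $m_i=1$.

**Stage 1 (within clusters).** For $t=0,\dots,BJ-1$, do the following for both $z=y$ and $z=m$.

1. Put $\hat z_i=0$ if $i\in S_t$, and $\hat z_i=z_i$ otherwise.
2. Update $z_i\leftarrow z_i-\sum_j w_{ij}^t(\hat z_i-\hat z_j)$.
3. Each $i\in S_t\setminus R$ transfers all of $z_i$ to its neighboring representative with the smallest identifier.

**Stage 2 (between clusters).** Repeat the following phase of $BN$ steps.

1. Each representative $r$ that has not yet been counted starts with the triple (identifier, $y_r$, $m_r$).
2. At every step, each agent broadcasts the triple with the smallest identifier that it has seen in this phase.
3. At the end of the phase, each agent adds the two values in its triple to two running totals. The owner of that triple marks itself as counted.

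Stop after the first phase in which no triple is seen.

**Output.** Every agent outputs $\sum_{r\in R}y_r\big/\sum_{r\in R}m_r$, or $0$ if $R$ is empty.

---

Under (H), a step of Stage 1 takes three exchanges. The first reveals identifiers and membership in $R$. The second reveals $\hat d_i^t$ and $\hat z_i$. The third performs the transfers. Under (O), each agent broadcasts $\hat z_i$ and there are no transfers. Stage 2 is valid under both protocols.

The agents never construct clusters explicitly. An input may end up divided among several representatives, and $m_r$ records the effective size of the cluster of $r$. The output is the mean of the cluster averages $y_r/m_r$ with weights $m_r$. These weights undo the imbalance, as the factors $n_i+1$ do in [1].

For the analysis, write a step of Stage 1 as $z^{t+1}=A_tz^t$. Let $u^t$ be $z^t$ with its entries in $R$ set to zero. Let $L_t$ be the Laplacian with weights (3), and let $Q_t$ be the diagonal projection that zeroes the entries in $S_t$. Define

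$$M_t=Q_t(I-L_t)Q_t,\qquad \Phi=M_{BJ-1}\cdots M_0,$$

$$q_t(u)=u^\top(I-M_t)u=\sum_{i\in S_t}u_i^2+\sum_{\{i,j\}\in\mathcal E_t}w_{ij}^t\big((Q_tu)_i-(Q_tu)_j\big)^2. \tag{4}$$

The matrices $A_t$ are unbalanced and time-varying, but they share an explicit left eigenvector. This reduces the error to a remainder governed by the symmetric matrices $M_t$.

**Lemma 1.**

1. For all $t$ and all $r\in R$, we have $\mathbf 1^\top A_t=\mathbf 1^\top$ and $A_te_r=e_r$. Moreover, $u^{t+1}=M_tu^t$ and $0\preceq M_t\preceq I$.
2. Stage 2 ends after $|R|+1$ phases, and every agent then knows $\sum_{r\in R}y_r$ and $\sum_{r\in R}m_r$.
3. If $\|\Phi\|\le\eta$, then (1) holds with $\varepsilon=2\eta$.

**Proof.** See Appendix A. ∎

The next lemma supplies the clusters used in the analysis. Its edge lengths are matched to the weights (3), so that high degrees cause no loss.

**Lemma 2.** Let $\mathcal H$ be a connected graph on $[n]$ with degrees $D_i$, and let $2\le s\le n$. Give each edge the length $\ell_{ij}=\min\{s,\max\{D_i,D_j\}\}$. Then $\mathcal H$ contains at most $n$ edge-disjoint trees with these properties:

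1. together they cover all vertices;
2. each has between $s$ and $3s$ vertices;
3. every path within one of them has length at most $32s$.

**Proof.** See Appendix B. ∎

For each $k$, fix such a family of trees for $\mathcal H_k$, chosen as a function of $\mathcal H_k$ alone. Call the $k$th window *good* if both of the following hold:

- **(G1)** every tree of the family contains a representative;
- **(G2)** at every step $t$ of the window, every agent with $d_i^t\ge s$ has a representative among its neighbors.

**Lemma 3.** If the $k$th window is good, then

$$\|M_{(k+1)B-1}\cdots M_{kB}\|^2\le1-\frac1{2B^2\kappa}.$$

**Proof.** See Appendix C. ∎

We can now state the main result.

**Theorem 1.** Let Assumptions 1–3 hold and take $\eta=\varepsilon/2$. With probability at least $1-\delta$, Algorithm 1 gives all agents the same output, satisfies (1) for every input $x$, and stops after $T$ steps, where

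$$T=O\Big(B^4N^{4/3}\ln\frac2\varepsilon+BN^{4/3}\ln\frac{BN}\delta\Big)\quad\text{under (H)},$$

$$T=O\Big(B^3N^{5/3}\ln\frac2\varepsilon+BN^{5/3}\ln\frac{BN}\delta\Big)\quad\text{under (O)}.$$

**Proof.** See Appendix D. ∎

The exponents come from balancing the two stages. For fixed $B$ and up to logarithms, Stage 1 takes $s^2$ steps under (H) and $Ns^2$ steps under (O). Stage 2 takes $N^2/s$ steps.

The speed-up does not rely on messages of unlimited precision.

**Theorem 2.** Let Assumptions 1–3 hold, and let the inputs be integers with $|x_i|\le X$ for a known $X\ge1$. Algorithm 1 has an integer version with messages of $O(\log(BUX))$ bits such that, with probability at least $1-\delta$, every agent obtains $\sum_ix_i$ and $n$ exactly. It stops within

$$O\big(B^4N^{4/3}\ln(NX/\delta)\big)\ \text{ steps under (H)},\qquad O\big(B^3N^{5/3}\ln(NX/\delta)\big)\ \text{ steps under (O)}.$$

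**Proof.** See Appendix E. ∎

The number $N$ can be computed beforehand by a variant of the approximate counting method of [9].

**Proposition 1.** Let Assumptions 1 and 2 hold, and suppose that the agents know some $U\ge n$ but not $N$. Using one-bit broadcasts, with probability at least $1-\delta$ they agree on an integer $N\in(n,4n)$. They finish simultaneously, at the end of a window, after $O(Bn\ln(U/\delta))$ steps.

**Proof.** See Appendix F. ∎

**Remark 2.** Let $B=1$, and let $U$, $X$ and $1/\delta$ be polynomial in $n$. Proposition 1 followed by Theorem 2 gives exact counting and summation with $O(\log n)$-bit messages. The time is $O(n^{5/3}\log n)$ under (O) and $O(n^{4/3}\log n)$ under (H). The previous bounds were $O(n^2)$ in [9] and $O(n^2/\log n)$ in [10]. For real inputs, Theorem 1 improves the $O(n^2\log(1/\varepsilon))$ bound of [5].

**Remark 3.** The algorithms of [5,9] are deterministic, so they also work against an adversary that observes the agents' states. Algorithm 1 does not. An adversary that knows $R$ can put all representatives at one end of a path, and the remainder then decays on the time scale $n^2$. We have also not optimized the dependence on $B$, which is linear in [5].

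## 4 Example

This section exhibits a small family of graphs on which the usual form of acceleration fails.

Fix an integer $c\ge1$ and take $n$ large. Place the agents on a circle. Let $\mathcal C(k)$ be the graph that joins each agent to the $k$ nearest agents on each side. Consider the $c+1$ connected graphs $\mathcal C(k_0),\dots,\mathcal C(k_c)$, where

$$k_0=1,\qquad k_j=\Big\lfloor\frac{jn}{2c+2}\Big\rfloor\quad(j=1,\dots,c).$$

Let $W_t$ be the lazy Metropolis matrix of $\mathcal G_t$. It is stochastic, with weight $1/(2\max\{d_i^t,d_j^t\})$ on each edge $\{i,j\}$.

A *linear scheme of order $c$* keeps a matrix $Z^t$ with one row per agent and any number of columns, and runs

$$Z^0=xg^\top,\qquad Z^{t+1}=\sum_{l=0}^cW_t^{\,l}Z^tC_{t,l},\qquad \hat x=Z^Th. \tag{5}$$

Here $Z^T$ is the state at the final time $T$. The vectors $g,h$ and the matrices $C_{t,l}$ may depend on $n$ and $\varepsilon$, but not on the graphs or the inputs. This class allows $c$ exchanges per step and unlimited memory. It includes Chebyshev iterations and the momentum method of [7].

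**Proposition 2.** There are $\gamma>0$ and $n_0$, depending only on $c$, with the following property. If $n\ge n_0$ and a scheme (5) satisfies (1) for all inputs and all sequences drawn from $\mathcal C(k_0),\dots,\mathcal C(k_c)$, then $T\ge\gamma n^2\ln(1/\varepsilon)$.

**Proof.** See Appendix G. ∎

Every such sequence satisfies Assumption 1 with $B=1$. On each of them, Algorithm 1 under (H) needs only $O(n^{4/3}\ln(n/\varepsilon))$ steps with high probability. The gain in Theorem 1 therefore cannot be obtained by tuning the coefficients of a scheme (5).

## 5 Conclusion

We have shown that averaging, summation and counting on arbitrarily time-varying undirected graphs do not require quadratic time, provided that the graphs are independent of the agents' coin flips. The algorithm creates a two-level structure with random representatives. An explicit left eigenvector keeps track of the total, and the remainder contracts in the Euclidean norm.

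Two questions remain open. The only general lower bound we know is $\Omega(n)$, so the exponents $4/3$ and $5/3$ may not be optimal. We also do not know whether a deterministic algorithm, or one that withstands an adaptive adversary, can achieve an exponent below $2$.

## Appendix

### A Proof of Lemma 1

1) The weights are symmetric, so Step 2 of Stage 1 preserves the sum of the entries. So does Step 3. Hence $\mathbf 1^\top A_t=\mathbf 1^\top$. The content of a representative is never sent to another agent, so $A_te_r=e_r$.

An unserved agent $i$ ends the step with $((I-L_t)Q_tu^t)_i$. A served agent outside $R$ ends it with zero. Thus $u^{t+1}=M_tu^t$.

The matrix $M_t$ is symmetric, and its rows indexed by $S_t$ vanish. For $i\notin S_t$, (3) gives $\omega_i:=\sum_jw_{ij}^t\le1/2$. Row $i$ has diagonal entry $1-\omega_i$, and its other entries are nonnegative with sum at most $\omega_i$. By Gershgorin's theorem, all eigenvalues lie in $[0,1]$.

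2) Within a phase, the triple with the smallest identifier is never displaced. By Assumption 1, it reaches at least one new agent in each window until all agents have it. A phase consists of $N\ge n$ windows. Each of the first $|R|$ phases therefore counts exactly one new representative, and the next phase is silent.

3) Since $Q_0$ zeroes the entries in $R$, the final remainders of $y$ and $m$ are $\Phi x$ and $\Phi\mathbf 1$. By part 1),

$$\sum_{r\in R}y_r=n\bar x-\mathbf 1^\top\Phi x,\qquad\sum_{r\in R}m_r=n-\mathbf 1^\top\Phi\mathbf 1\ge(1-\eta)n.$$

Consequently,

$$|\hat x_i-\bar x|=\frac{|\mathbf 1^\top\Phi(x-\bar x\mathbf 1)|}{\sum_{r\in R}m_r}\le\frac{\eta}{1-\eta}\cdot\frac{\|x-\bar x\mathbf 1\|}{\sqrt n}.$$

As $\eta\le1/2$, this gives (1) with $\varepsilon=2\eta$. ∎

### B Proof of Lemma 2

*Step 1. Every vertex $v$ has at least $s$ vertices within $\ell$-distance $8s$.*

Let $V_h$ be the set of vertices within $h$ hops of $v$. Let $h\ge0$ be the largest integer with $|V_h|<s$. It exists because $|V_0|=1<s\le n$ and $\mathcal H$ is connected. Then $|V_{h+1}|\ge s$.

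Take a vertex of $V_{h+1}$ and a path $v=v_0,\dots,v_k$ to it with the fewest hops, so that $k\le h+1$. By minimality, no vertex of $\mathcal H$ is adjacent to more than three vertices of this path. All neighbors of the vertices $v_a$ with $a\le h-1$ lie in $V_h$. Hence the degrees of these vertices sum to at most $3|V_h|<3s$.

Since $\ell_{ij}\le D_i+D_j$, the path edges between these vertices have total length at most $6s$. The path has at most two other edges, each of length at most $s$. Its total length is therefore at most $8s$.

*Step 2. A forest of small radius.*

Choose a maximal set of centers with pairwise $\ell$-distances greater than $16s$. Every vertex is then within distance $16s$ of some center. Take a spanning forest in which each vertex is joined to a nearest center by a shortest path. Every path in this forest has length at most $32s$.

A vertex within distance $8s$ of a center is strictly closer to that center than to any other. By Step 1, each tree of the forest has at least $s$ vertices, and so at least $b:=s-1\ge1$ edges.

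*Step 3. Splitting the trees.*

Suppose that a tree has more than $3b$ edges. Root it, and choose a deepest vertex whose subtree has at least $b$ edges. A branch at this vertex consists of a child's subtree and the edge joining it, and has at most $b$ edges.

Collect branches until they contain at least $b$ edges. They form a tree with at most $2b-1$ edges. Split this tree off, keeping the chosen vertex in both parts. What remains is a tree with more than $b$ edges.

Repeating this gives edge-disjoint trees that cover all vertices. Each has between $b$ and $3b$ edges, and hence between $s$ and $3s$ vertices. They are subtrees of the forest, so the bound $32s$ persists. There are at most $n$ of them, because the forest has fewer than $n$ edges. ∎

### C Proof of Lemma 3

Number the steps of the window $0,\dots,B-1$. We first prove that

$$\|u\|^2\le\kappa\sum_{t=0}^{B-1}q_t(u)\qquad\text{for all }u\in\mathbb R^n. \tag{6}$$

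For each tree edge $e=\{i,j\}$, fix a step $t(e)$ at which $e$ is present. Let

$$a_e=w_{ij}^{t(e)}\big((Q_{t(e)}u)_i-(Q_{t(e)}u)_j\big)^2$$

be its term in (4). Let $\Gamma\supseteq R$ be the set of agents that are served at least once in the window. The trees are edge-disjoint, so

$$\sum_ea_e+\sum_{g\in\Gamma}u_g^2\le\sum_{t=0}^{B-1}q_t(u). \tag{7}$$

For each $v\notin\Gamma$, choose a tree $\mathcal T(v)$ that contains $v$. By (G1), this tree contains a representative. Follow the tree path from $v$ towards it, and stop at the first vertex $g(v)\in\Gamma$. Every edge of the resulting path has an endpoint that is never served in the window.

*Protocol (O).* Here $\Gamma=R$, and $Q_tu$ does not depend on $t$ and vanishes at $g(v)$. The path has fewer than $3s$ edges, each of weight $1/(2N)$. The Cauchy–Schwarz inequality gives

$$u_v^2\le6Ns\sum_{e\in\mathcal T(v)}a_e.$$

Each tree is chosen by at most $3s$ vertices. Summing over $v$ and using (7) yields (6) with $\kappa=18Ns^2$.

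*Protocol (H).* Let $e$ be an edge of the path. By (G2), an endpoint of $e$ that is unserved at step $t(e)$ has fewer than $s$ neighbors at that step. Its degree at that step is also at most its degree in $\mathcal H_k$. Hence the weight of $e$ is at least $1/(2\ell_e)$, and the difference of $Q_{t(e)}u$ across $e$ is at most $\sqrt{2\ell_ea_e}$ in absolute value.

At all vertices of the path other than $g(v)$, the projections $Q_t$ leave $u$ unchanged. Put $\theta_v=1$ if $g(v)$ is unserved at the step assigned to the last edge of the path, and $\theta_v=0$ otherwise. Then

$$|u_v|\le\sum_{e\in\text{path}}\sqrt{2\ell_ea_e}+\theta_v|u_{g(v)}|.$$

The path has length at most $32s$, so the Cauchy–Schwarz inequality gives

$$u_v^2\le128s\sum_{e\in\mathcal T(v)}a_e+2\theta_vu_{g(v)}^2. \tag{8}$$

Fix $g\in\Gamma$, and count the vertices $v$ with $g(v)=g$ and $\theta_v=1$. The last edge of the path from $v$ is present at a step when $g$ is unserved. By (G2), there are fewer than $Bs$ such edges at $g$. Each lies in at most one tree, and that tree has at most $3s$ vertices. The count is therefore at most $3Bs^2$.

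Summing (8) over $v\notin\Gamma$ and adding the entries in $\Gamma$, we obtain

$$\|u\|^2\le384s^2\sum_ea_e+(6Bs^2+1)\sum_{g\in\Gamma}u_g^2.$$

Together with (7), this proves (6) with $\kappa=384Bs^2$.

*From (6) to contraction.* Let $u^0$ be arbitrary, let $u^{t+1}=M_tu^t$, and put $\Delta=\sum_{t=0}^{B-1}q_t(u^t)$. Since $0\preceq M_t\preceq I$, we have $M_t^2\preceq M_t$ and $(I-M_t)^2\preceq I-M_t$. Therefore

$$\|u^{t+1}\|^2\le\|u^t\|^2-q_t(u^t),\qquad\|u^{t+1}-u^t\|^2\le q_t(u^t).$$

It follows that $\|u^B\|^2\le\|u^0\|^2-\Delta$ and $\|u^t-u^0\|^2\le t\Delta$.

The form $q_t$ is positive semi-definite and bounded by $\|\cdot\|^2$. Hence

$$q_t(u^0)\le2q_t(u^t)+2\|u^t-u^0\|^2.$$

Summing over $t$ and using (6) gives

$$\|u^0\|^2\le\kappa\big(2+B(B-1)\big)\Delta\le2B^2\kappa\Delta.$$

Thus $\|u^B\|^2\le\big(1-1/(2B^2\kappa)\big)\|u^0\|^2$. ∎

### D Proof of Theorem 1

By Assumption 2, the trees and the neighborhoods are independent of $R$. A fixed set of at least $s$ agents contains no representative with probability at most $(1-p)^s\le e^{-\lambda}$. Conditions (G1) and (G2) involve at most $n+Bn\le2BN$ such sets. A given window therefore fails to be good with probability at most

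$$2BNe^{-\lambda}=\delta/4.$$

By Markov's inequality, with probability at least $1-\delta/2$, more than half of the first $J$ windows are good. No independence between windows is needed here. On this event, Lemma 3, the bound $\|M_t\|\le1$ and (2) give

$$\|\Phi\|\le\Big(1-\frac1{2B^2\kappa}\Big)^{J/4}\le\exp\Big(-\frac J{8B^2\kappa}\Big)\le\eta. \tag{9}$$

The event does not involve $x$. By Lemma 1, (1) then holds for every input.

It remains to bound $|R|$. If $p=1$, then $|R|=np$. If $p<1$, then $np\ge sp=\lambda$, and the Chernoff bound gives

$$\Pr(|R|>3np)\le(e^2/27)^{np}\le e^{-\lambda}\le\delta/2.$$

So with probability at least $1-\delta$, both (9) and $|R|\le3N\lambda/s$ hold. The total number of steps is then

$$T\le BJ+BN\Big(\frac{3N\lambda}s+1\Big). \tag{10}$$

Substituting $s$, $\kappa$ and $J$ gives the two stated bounds. ∎

### E Proof of Theorem 2

Take $\eta=1/(8NX)$ and $K=8BJN^2$. Initialize $y_i=Kx_i$ and $m_i=K$. In Step 2 of Stage 1, round each flow $w_{ij}^t(\hat z_i-\hat z_j)$ towards zero to an integer. At the end, output the integers nearest to $\sum_{r\in R}y_r/K$ and $\sum_{r\in R}m_r/K$.

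Rounding towards zero is an odd function, so the flows remain antisymmetric. The total of each register is conserved exactly.

Consider the register $y$. The register $m$ is the special case $x=\mathbf 1$. The remainder obeys

$$u^{t+1}=M_tu^t+\xi^t,$$

where every entry of the rounding error $\xi^t$ has absolute value less than $N$. On the event (9),

$$\|u^{BJ}\|\le\eta KX\sqrt n+BJN\sqrt n.$$

By conservation,

$$\Big|\sum_{r\in R}y_r-K\sum_ix_i\Big|=|\mathbf 1^\top u^{BJ}|\le\eta KXn+BJNn\le\frac K4.$$

The nearest integer is therefore the exact sum. The running time follows from (10).

For the message length, $\|M_t\|\le1$ gives $\|u^t\|\le KX\sqrt N+BJN^{3/2}$ at all times. Each flow and each transfer is bounded by a polynomial in $N$ times this quantity. A representative accumulates such amounts for $BJ$ steps. All transmitted values are thus integers bounded by a polynomial in $B$, $N$ and $X$. Identifiers are at most $U$, and $N\le4U$. Hence $O(\log(BUX))$ bits suffice. ∎

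### F Proof of Proposition 1

Let $\nu=\lceil120\ln(U^2/\delta)\rceil$. For $j=1,2,\dots$, put $N_j=2^j$ and run $\nu$ independent trials.

In a trial, each agent raises a flag with probability $1/N_j$. For the next $N_j$ windows, each agent broadcasts whether it has seen a flag. An agent stops with $N=N_j$ if it has seen a flag in fewer than $0.565\,\nu$ of the $\nu$ trials.

Fix a trial and an agent. Consider the set of agents whose flag would reach it by the end of the trial. This set is determined by the graphs. By Assumption 1, applied backwards in time, it has at least $\min\{n,N_j\}$ elements. There are three observations.

- If $N_j\le n$, the agent sees a flag with probability at least $1-1/e>0.63$.
- If $N_j>n$, every flag reaches every agent, so all agents take the same decision.
- If $N_j\ge2n$, a flag is raised with probability at most $1/2$.

Call it an error if some agent stops when $N_j\le n$, or if the agents do not stop at the first $j$ with $N_j\ge2n$. There are at most $n\log_2n+1\le U^2$ such events. By Hoeffding's inequality, each has probability at most

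$$\exp(-2\cdot0.065^2\,\nu)\le\delta/U^2.$$

If no error occurs, all agents stop together with $n<N<4n$. The time used is at most $\sum_{j:\,N_j<4n}\nu BN_j\le8\nu Bn$. ∎

### G Proof of Proposition 2

The vector $\varphi$ with entries $\varphi_i=\cos(2\pi i/n)$ is nonzero and has mean zero. It is an eigenvector of the lazy Metropolis matrix of $\mathcal C(k_j)$, with eigenvalue

$$\mu_j=\frac12+\frac1{2k_j}\sum_{l=1}^{k_j}\cos\frac{2\pi l}n.$$

We have $\mu_0=\cos^2(\pi/n)=1-O(n^{-2})$. For $j\ge1$, as $n\to\infty$,

$$\mu_j\to\frac12+\frac{\sin\vartheta_j}{2\vartheta_j},\qquad\vartheta_j=\frac{\pi j}{c+1}.$$

These limits are distinct and smaller than $1$. For large $n$, the numbers $\mu_0,\dots,\mu_c$ are therefore separated by a positive amount that depends only on $c$.

Let $\beta_0,\dots,\beta_c$ be the Lagrange basis polynomials for these nodes. Then $\beta_0(1)=1+O(n^{-2})$. For $j\ge1$, the value $\beta_j(1)$ contains the factor $1-\mu_0$, and so is $O(n^{-2})$. Here the constants depend on $c$. Thus, for some $C=C(c)$,

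$$\sum_{j=0}^c|\beta_j(1)|\le1+\frac C{n^2}.$$

Suppose that the input $x$ is an eigenvector of every $W_t$, with eigenvalue $\zeta_t$. By (5), the output is $P(\zeta_0,\dots,\zeta_{T-1})\,x$. The polynomial $P$ is determined by the scheme and has degree at most $c$ in each variable.

Applying (1) to $x=\mathbf 1$ gives $P(1,\dots,1)=1$. Applying (1) to $x=\varphi$, for every admissible sequence, gives $|P|\le\varepsilon$ on $\{\mu_0,\dots,\mu_c\}^T$. Interpolating in each variable in turn, we obtain

$$1=P(1,\dots,1)\le\varepsilon\Big(1+\frac C{n^2}\Big)^T.$$

Hence $T\ge(n^2/C)\ln(1/\varepsilon)$. ∎
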